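\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}
\newcommand{\Lc}{L^2_{\mathrm{comp}}}
\newcommand{\Ll}{L^2_{\mathrm{loc}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Fractional Lorentzian Calder\'on problem with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness in the Calder\'on problem for the nonlocal equation $(\Box_g+V)^\alpha u+qu=f$, $0<\alpha<1$, on globally hyperbolic spacetimes that are ultrastatic for large $|t|$. Sources and observations are confined to an arbitrarily thin static tube around the world line of one observer. These data determine the order $\alpha$ and, up to an isometry, the manifold, the metric, and both potentials. At intermediate times the coefficients outside the tube may depend on time and space in any smooth way. No analyticity, smallness, curvature, or nontrapping condition is imposed.
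\end{abstract}

\maketitle

\section{Introduction and statement of results}

The Lorentzian Calder\'on problem asks whether a medium that changes in time can be recovered from the linear waves passing through it. In geometric terms, let $(M,g)$ be a globally hyperbolic Lorentzian manifold of signature $(-,+,\dots,+)$, let $\Box_g=-\operatorname{div}_g\nabla_g$ be its wave operator, and let $V$ be a smooth function. One wishes to find $g$ and $V$, up to a diffeomorphism, from measurements of solutions to $(\Box_g+V)u=0$ on a timelike boundary or on an open set. For time independent coefficients this is achieved by the boundary control method \cite{Be}, \cite{BK}. The method rests on Tataru's unique continuation theorem \cite{Ta95}, and under geometric assumptions it extends to coefficients that are analytic in time \cite{Es}. For smooth time dependence, unique continuation across general timelike surfaces fails \cite{Al}, and the results in the literature are more special. The potential is determined when the metric is known and satisfies curvature bounds \cite{AFO}. Rigidity of the Minkowski metric is proved in \cite{ORS1}, and a large perturbation of it is compared with a small one in \cite{ORS2}. Separable wave speeds are treated in \cite{CJLT}, and counterexamples on infinite cylinders are given in \cite{OS}. General conformal classes are recovered in \cite{KLU} by means of nonlinear waves.

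Here we solve a fractional version of this problem, in which both metrics are unknown and neither is close to a model. Let $V$ be real valued and put $P=\Box_g+V$. For $z\ge0$, let $G_z^+$ and $G_z^-$ be the forward and backward Green operators of the Klein--Gordon operator $P+z$. Thus
\[
(P+z)G_z^\pm f=f,\qquad \supp G_z^\pm f\subset J^\pm(\supp f),
\]
where $J^\pm$ denote the causal future and past. We write $I^\pm$ for the chronological future and past. For $\alpha\in(0,1)$ we define the causal fractional powers of $P$ by Balakrishnan's formula \cite{Ba},
\begin{equation}\label{eq_def}
P_\pm^{-\alpha}f=c_\alpha\int_0^\infty z^{-\alpha}G_z^\pm f\,dz,\qquad c_\alpha=\frac{\sin\pi\alpha}{\pi}.
\end{equation}
On Minkowski space, with $V=0$, these are the hyperbolic potentials of M.~Riesz \cite{Ri}.

Fix a nonempty smooth Riemannian manifold $(\omega,h)$ of dimension $n\ge1$, and let
\[
\cO=\R\times\omega
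\]
be the observation set. We call $(M,g,V,q)$ \emph{admissible} if $M=\R\times N$, where $N$ is a smooth connected manifold without boundary containing $\omega$ as an open subset, $g$ is a smooth time orientable Lorentzian metric on $M$, $V\in C^\infty(M;\R)$, $q\in C^\infty(M;\C)$, and the following holds for some $T>0$.
\begin{itemize}
\item[(A1)] We have $g=-dt^2+h$ on $\cO$, and $g=-dt^2+h_\pm$ for $\pm t\ge T$, where $h_\pm$ are complete Riemannian metrics on $N$.
\item[(A2)] The sets $\{t=T\}$ and $\{t=-T\}$ are Cauchy hypersurfaces.
\item[(A3)] We have $V=q=0$ on $\cO$ and for $|t|\ge T$.
\end{itemize}
We take $\p_t$ to be future directed on $\cO$. The manifold $N$ may be closed or noncompact, and $T$ may be increased at will. In the region $\{|t|<T\}\setminus\cO$, which need not be bounded, the only restriction on the coefficients is (A2).

For $f\in C_0^\infty(\cO)$ we consider the forward problem for the equation
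\[
(\Box_g+V)^\alpha u+qu=f\quad\text{in }M,
\]
understood in the integrated form
\begin{equation}\label{eq_main}
u=P_+^{-\alpha}(f-qu),\qquad \supp u\subset J^+(\supp f).
\end{equation}
By Proposition \ref{prop_direct} below, it has a unique solution $u=u^f\in\Ll(M)$. The local source--to--solution map is
\[
L^\alpha_{M,g,V,q}f=u^f|_{\cO}.
\]
The question is whether this map determines $\alpha$ and $(M,g,V,q)$. An isometry that fixes $\cO$ and transports the potentials leaves it unchanged. We show that there is no other obstruction.

\begin{thm}\label{thm_main}
Let $\alpha_1,\alpha_2\in(0,1)$, and let $(M_j,g_j,V_j,q_j)$, $j=1,2$, be admissible for the same $(\omega,h)$. Assume that
\begin{equation}\label{eq_data}
L^{\alpha_1}_{M_1,g_1,V_1,q_1}f=L^{\alpha_2}_{M_2,g_2,V_2,q_2}f,\qquad f\in C_0^\infty(\cO).
\end{equation}
Then $\alpha_1=\alpha_2$, and there is a diffeomorphism $\Phi:M_1\to M_2$ such that
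\[
\Phi^*g_2=g_1,\qquad V_2\circ\Phi=V_1,\qquad q_2\circ\Phi=q_1,\qquad \Phi|_{\cO}=\mathrm{Id}.
\]
\end{thm}

The set $\omega$ may be arbitrarily small. For compactly supported perturbations of the Minkowski metric, the class considered in \cite{ORS1}, the theorem takes the following form.

\begin{cor}\label{cor_main}
Let $K\subset\R^{1+n}$ be compact, and let $\omega\subset\R^n$ be a nonempty open set with $(\R\times\omega)\cap K=\emptyset$. For $j=1,2$, let $g_j$ be a smooth globally hyperbolic metric on $\R^{1+n}$ that equals the Minkowski metric outside $K$, and let $V_j$ (real) and $q_j$ be smooth and supported in $K$. If \eqref{eq_data} holds, then so does the conclusion of Theorem \ref{thm_main}, and $\Phi$ is the identity outside a compact set.
\end{cor}

\begin{rem}
When $n=1$, a conformal factor equal to one on $\cO$ is invisible in the data of the local equation $\Box_gu=f$. Theorem \ref{thm_main} shows that it is visible for every $\alpha<1$.
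\end{rem}

The fractional Calder\'on problem goes back to Ghosh, Salo, and Uhlmann \cite{GSU}, who recovered a potential in Euclidean space. Feizmohammadi, Ghosh, Krupchyk, and Uhlmann \cite{FGKU} determined a closed Riemannian manifold from local data for $(-\Delta_g)^\alpha$. Complete manifolds and exterior data are treated in \cite{CO} and \cite{FGKRSU}. For $(-\Delta_g)^\alpha+q$ on a closed manifold, Feizmohammadi, Krupchyk, and Uhlmann recovered both $g$ and $q$, first under geometric assumptions \cite{FKU24} and then in general \cite{FKU26}. Theorem \ref{thm_main} is a Lorentzian counterpart of \cite{FKU26}. Uniqueness for the local Riemannian problem has been announced in \cite{OAI}, and we make no use of it. Evolution problems have been studied for operators such as $(\p_t-\Delta)^\alpha+q$ in \cite{LLR} and $\p_t^2+(-\Delta)^\alpha+q$ in \cite{KLW}. Fractional powers of wave operators appear, for other purposes, in \cite{EGV} and \cite{DW}.

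\begin{rem}
We know of no earlier uniqueness result for fractional powers of a wave operator with a time dependent metric, even when $V=q=0$. Theorem \ref{thm_main} does not cover $\alpha=1$. Its proof uses the infinite length of $\cO$ and the ultrastatic ends, and we do not know whether a bounded tube determines the causal diamond that it spans.
\end{rem}

We turn to the ideas of the proof. The first one is taken from \cite{FGKU}, which in turn builds on \cite[Proposition 3.1]{GU}. Powers of the local operator commute with the fractional power and can be applied within the observation set. This turns \eqref{eq_data} into the vanishing of all moments of a function of the parameter in \eqref{eq_def}. In \cite{FGKU} the moment problem is determinate because of Gaussian bounds for the heat kernel. No such decay is available for $G_z^+$, and we obtain a substitute by taking the Laplace transform along the tube. To remove $q$, we use the moment argument twice, once in the observation variable and once in the source variable. The second time, the Green operator of $P+z$ appears as an atom, while the terms containing $q$ form a density, so the two separate. This leads to the following problem, in which $G^\pm_{j,z}$ are the Green operators of $\Box_{g_j}+V_j+z$.

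\begin{thm}\label{thm_res}
Let $(M_j,g_j,V_j,0)$, $j=1,2$, be admissible for the same $(\omega,h)$. Assume that
\begin{equation}\label{eq_res}
(G^+_{1,z}f)|_{\cO}=(G^+_{2,z}f)|_{\cO},\qquad f\in C_0^\infty(\cO),\quad z>0.
\end{equation}
Then there is a diffeomorphism $\Phi:M_1\to M_2$ with $\Phi^*g_2=g_1$, $V_2\circ\Phi=V_1$, and $\Phi|_{\cO}=\mathrm{Id}$.
\end{thm}

In the Riemannian case one would now quote the boundary control method. That is not possible here, since the coefficients depend on time. Instead we write $z=m^2$ and introduce the variable $y$ dual to the mass $m$. The operator $P-\p_y^2$ is hyperbolic on $M\times\R$, and its coefficients are independent of the spacelike variable $y$. We adapt the method so that $y$ plays the part of time, and the time separation function that of the Riemannian distance.

Let $\tau(p,x)$ be the supremum of the lengths of future directed causal curves from $p$ to $x$, with $\tau(p,x)=0$ if there are none. For sets we put $\tau(K,x)=\sup_{p\in K}\tau(p,x)$, and similarly in the second variable. The unique continuation result that we need holds on any globally hyperbolic manifold.

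\begin{thm}\label{thm_ucp}
Let $(M,g)$ be smooth and globally hyperbolic, let $V\in C^\infty(M;\R)$, and let $u\in\mathcal{E}'(M)$. Let $W$ be the forward solution of
\[
(P-\p_y^2)W=u\otimes\delta(y)\quad\text{in }M\times\R.
\]
If $b=\tau(\supp u,x_0)>0$, then $(x_0,b)\in\supp W$. In particular, if $U\subset M$ is open and $G_z^+u=0$ on $U$ for all $z>0$, then $u=0$ on $I^-(U)$.
\end{thm}

We prove it by combining Tataru's theorem with a maximum principle, using Calabi's device \cite{Ca} to avoid the cut locus. Several other ingredients have known antecedents. Our formula for inner products is an analogue of the Blagoveshchenskii identity of the boundary control method. Spacetime inner products of superpositions of different masses occur in \cite{FR}. The passage from a Hilbert space to a manifold through an algebra of distance functions is in the spirit of \cite{BD}. Time separation functions are used as data in \cite{LOY}, and solutions serve as coordinates in \cite{LLS}. The last step in the recovery of $q$ is the duality argument of \cite{GSU}.

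In Section \ref{sec_main} we deduce Theorem \ref{thm_main} and Corollary \ref{cor_main} from Theorems \ref{thm_res} and \ref{thm_ucp}. Theorem \ref{thm_ucp} is proved in Section \ref{sec_ucp}, and Theorem \ref{thm_res} in Section \ref{sec_res}. Section \ref{sec_direct} treats the direct problem and is independent of the others.

\section{Proof of Theorem \ref{thm_main} and Corollary \ref{cor_main}}\label{sec_main}

\subsection{Green operators}
We write $\langle u,v\rangle=\int uv\,dV_g$, without complex conjugation. The following facts on globally hyperbolic manifolds can be found in \cite{BGP}, \cite{Bar}, and \cite[Chapter 14]{ON}. Let $K,K'$ be compact and let $\Sigma$ be a Cauchy hypersurface. Then $J^\pm(K)$ are closed, and $J^+(K)\cap J^-(K')$ and $J^+(K)\cap J^-(\Sigma)$ are compact. The operators $G_z^\pm$ extend to $\mathcal E'(M)$ and are transposes of each other. Moreover, $G_z^+\varphi$ is the only solution of $(P+z)u=\varphi$ supported in the causal future of a compact set. Each of our statements has a time reversed version, which we use without separate proof.

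The energy estimate, recalled in \eqref{eq_energy} below, gives
\begin{equation}\label{eq_H1}
\|G_z^\pm\varphi\|_{H^1(K')}\le C\|\varphi\|_{L^2},\qquad \supp\varphi\subset K,
\end{equation}
with $C$ independent of $z\ge0$. It also shows that $G_z^\pm\varphi$ depends continuously on $z$ in $\Ll$. For $f\in C_0^\infty(M)$ we have
\begin{equation}\label{eq_decay}
G_z^\pm f=z^{-1}(f-G_z^\pm Pf).
\end{equation}
Hence \eqref{eq_def} converges in $\Ll$ for such $f$. By transposition it converges in the sense of distributions for $f\in\Lc(M)$.

From now on let $(M,g,V,q)$ be admissible. Then
\begin{equation}\label{eq_visible}
I^+(\cO)=I^-(\cO)=M.
\end{equation}
Indeed, by (A2) the past of any point contains a point with $t<-T$. The past of that point meets $\cO$, by (A1) and the connectedness of $N$. The future is treated in the same way.

\begin{prop}\label{prop_direct}
Let $\alpha\in(0,1)$. The operators $P_\pm^{-\alpha}:\Lc(M)\to\Ll(M)$ are continuous. If $v\in\Ll(M)$ is supported in $J^\pm(K)$, with $K$ compact, then the equation
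\begin{equation}\label{eq_volterra}
u+P_\pm^{-\alpha}(qu)=v
\end{equation}
has exactly one solution $u\in\Ll(M)$ supported in $J^\pm(K)$.
\end{prop}

The proof is given in Section \ref{sec_direct}. Note that $qu$ has compact support, by (A2) and (A3). If $u^\pm$ solve \eqref{eq_volterra} with right hand sides $v^\pm$, then
\begin{equation}\label{eq_recip}
\langle qu^+,v^-\rangle=\langle v^+,qu^-\rangle,
\end{equation}
since both sides equal $\langle qu^+,u^-\rangle+\langle qu^+,P_-^{-\alpha}(qu^-)\rangle$.

We shall need a bound for large times. Let $\Delta_+$ be the Laplacian of $h_+$. It is essentially self-adjoint on $C_0^\infty(N)$ since $h_+$ is complete \cite{St}. Let $\varphi\in\Lc(M)$ and $u=G_z^+\varphi$, and take $T$ so large that $\supp\varphi\subset\{t<T\}$. On $\{t\le T+1\}$ the function $u$ is supported in a fixed compact set and is bounded in $H^1$, uniformly in $z$. Let $\chi(t)$ be smooth, equal to $0$ for $t\le T$ and to $1$ for $t\ge T+1$. Then
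\[
(\p_t^2-\Delta_++z)(\chi u)=2\chi'\p_tu+\chi''u
\]
is bounded in $L^2$. Duhamel's formula gives $\|u(t)\|_{L^2(N,h_+)}\le Ct$ for $t\ge T+1$. Consequently, $u|_{\cO}$ vanishes for $t$ below a number independent of $z$, and
\begin{equation}\label{eq_growth}
\sup_{z\ge0}\int_\R e^{-st}\|(G_z^+\varphi)(t)\|_{L^2(\omega)}\,dt<\infty,\qquad s>0.
\end{equation}
We denote the Laplace transform by $\widetilde u(s)=\int_\R e^{-st}u(t)\,dt$.

If $f=\chi(t)\psi(x)$ with $\chi\in C_0^\infty((T,\infty))$ and $\psi\in C_0^\infty(\omega)$, then $G_z^+f$ is supported in the ultrastatic region $\{t>T\}$, and
\begin{equation}\label{eq_late}
\widetilde{G_z^+f}(s)=\widetilde\chi(s)(s^2+z-\Delta_+)^{-1}\psi.
\end{equation}

\subsection{A moment lemma}
Consider two admissible quadruples, and write $P_{j,\pm}^{-\alpha}$ for the corresponding operators \eqref{eq_def}.

\begin{lem}\label{lem_moment}
Let $\varphi_j\in\Lc(M_j)$ satisfy $\varphi_1=\varphi_2$ on $\cO$. Let $z_0>0$ and $f\in C_0^\infty(\cO)$, and put $r=G^+_{1,z_0}f-G^+_{2,z_0}f$ on $\cO$. Assume that
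\begin{equation}\label{eq_moment_hyp}
P_{1,+}^{-\alpha}\varphi_1-P_{2,+}^{-\alpha}\varphi_2=r\quad\text{on }\cO.
\end{equation}
Then $r=0$, and $G^+_{1,z}\varphi_1=G^+_{2,z}\varphi_2$ on $\cO$ for all $z>0$.
\end{lem}

\begin{proof}
Put $v_z=G^+_{1,z}\varphi_1-G^+_{2,z}\varphi_2$ on $\cO$. Then
\[
(\p_t^2-\Delta_h+z)v_z=0,\qquad (\p_t^2-\Delta_h+z_0)r=0\quad\text{in }\cO.
\]
Fix $s>0$. By \eqref{eq_growth}, the functions $\widetilde v_z=\widetilde v_z(s)$ are bounded in $L^2(\omega)$. Together with $\widetilde r=\widetilde r(s)$ they satisfy
\begin{equation}\label{eq_elliptic}
(\Delta_h-s^2)\widetilde v_z=z\widetilde v_z,\qquad (\Delta_h-s^2)\widetilde r=z_0\widetilde r\quad\text{in }\omega.
\end{equation}

Let $\psi\in C_0^\infty(\omega)$ and put $B(z)=\int_\omega\widetilde v_z\psi\,dV_h$. This function is continuous, and we claim that
\begin{equation}\label{eq_agmon}
|B(z)|\le Ce^{-c\sqrt z}
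\end{equation}
for some $c>0$. Take $\chi\in C_0^\infty(\omega;[0,1])$ equal to one on $\supp\psi$, take $c>0$ with $c|\nabla\chi|\le1/2$, and put $\rho=e^{c\sqrt z\chi}-1$. Testing the first equation in \eqref{eq_elliptic} with $\rho^2\overline{\widetilde v_z}$ gives, with norms in $L^2(\omega)$,
\[
\|\nabla(\rho\widetilde v_z)\|^2+(s^2+z)\|\rho\widetilde v_z\|^2=\big\||\nabla\rho|\,\widetilde v_z\big\|^2\le\frac z4\|(\rho+1)\widetilde v_z\|^2.
\]
Hence $\|\rho\widetilde v_z\|\le\|\widetilde v_z\|$, and \eqref{eq_agmon} follows.

Next we test \eqref{eq_moment_hyp} with $\Psi_R=\kappa(t/R)e^{-st}\psi(x)$, where $\kappa\in C_0^\infty(\R)$ equals one near zero. We have $z\langle v_z,\Psi_R\rangle=-\langle v_z,(\p_t^2-\Delta_h)\Psi_R\rangle$. Thus \eqref{eq_growth} gives $|\langle v_z,\Psi_R\rangle|\le C(1+z)^{-1}$, uniformly in $R\ge1$. Letting $R\to\infty$, we get
\[
c_\alpha\int_0^\infty z^{-\alpha}B(z)\,dz=\int_\omega\widetilde r\psi\,dV_h=:B_0.
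\]
This holds for every test function on $\omega$. Following \cite{FGKU}, we apply it to $(\Delta_h-s^2)^k\psi$ in place of $\psi$. By \eqref{eq_elliptic}, the result is that the measure
\[
d\mu(z)=c_\alpha z^{-\alpha}B(z)\,dz-B_0\delta_{z_0}
\]
on $[0,\infty)$ satisfies $\int z^k\,d\mu=0$ for $k=0,1,2,\dots$.

By \eqref{eq_agmon}, the function $\zeta\mapsto\int\cos(\zeta\sqrt z)\,d\mu(z)$ is holomorphic for $|\operatorname{Im}\zeta|<c$. Its Taylor series at the origin vanishes, so it vanishes on $\R$. Uniqueness for the cosine transform gives $\mu=0$. The atom and the density of $\mu$ vanish separately, that is, $B_0=0$ and $B=0$. As $s>0$ and $\psi$ are arbitrary, the lemma follows from the injectivity of the Laplace transform.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
We first determine the order. Let $f=\chi(t)\psi(x)$ be as in \eqref{eq_late}, with $\chi\ge0$ and $\psi$ real, both nonzero. Since $q=0$ on $J^+(\supp f)$, we have $u^f=P_+^{-\alpha}f$. By \eqref{eq_decay} and \eqref{eq_growth} we may take the Laplace transform under the integral sign in \eqref{eq_def}, and \eqref{eq_late} yields
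\[
\int_\omega\widetilde{u^f}(s)\psi\,dV_h=\widetilde\chi(s)\big((s^2-\Delta_+)^{-\alpha}\psi,\psi\big)_{L^2(N,h_+)}.
\]
Here $\widetilde\chi(s)>0$, and by the spectral theorem the last factor is asymptotic to $s^{-2\alpha}\|\psi\|^2_{L^2(\omega)}$ as $s\to\infty$. Thus \eqref{eq_data} implies $\alpha_1=\alpha_2=:\alpha$.

Now let $f\in C_0^\infty(\cO)$ be arbitrary. Let $u_j=u_j^f$ be the solutions of \eqref{eq_main}, and put $\varphi_j=f-q_ju_j\in\Lc(M_j)$. On $\cO$ we have $\varphi_1=\varphi_2=f$ and $P_{1,+}^{-\alpha}\varphi_1=P_{2,+}^{-\alpha}\varphi_2$. Lemma \ref{lem_moment}, with the zero source in the definition of $r$, gives
\begin{equation}\label{eq_first}
G^+_{1,z}\varphi_1=G^+_{2,z}\varphi_2\quad\text{on }\cO,\qquad z>0.
\end{equation}

We repeat the argument in the source variable. Fix $z>0$ and $f'\in C_0^\infty(\cO)$. Put $v_j=G^-_{j,z}f'$, and let $w_j$ be the backward solution of
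\[
w_j+P_{j,-}^{-\alpha}(q_jw_j)=v_j.
\]
By \eqref{eq_recip},
\[
\langle G^+_{j,z}\varphi_j,f'\rangle=\langle f,v_j\rangle-\langle q_ju_j,v_j\rangle
=\langle f,v_j\rangle-\langle P_{j,+}^{-\alpha}f,q_jw_j\rangle=\langle f,w_j\rangle.
\]
Since $f$ is arbitrary, \eqref{eq_first} shows that $w_1=w_2$ on $\cO$. In other words,
\[
P_{1,-}^{-\alpha}(q_1w_1)-P_{2,-}^{-\alpha}(q_2w_2)=G^-_{1,z}f'-G^-_{2,z}f'\quad\text{on }\cO.
\]
The functions $q_jw_j\in\Lc(M_j)$ vanish on $\cO$. By the time reversed Lemma \ref{lem_moment}, the right hand side is zero. Taking transposes we obtain \eqref{eq_res}. Theorem \ref{thm_res} now provides a diffeomorphism $\Phi$ with $\Phi^*g_2=g_1$, $V_2\circ\Phi=V_1$, and $\Phi|_{\cO}=\mathrm{Id}$.

It remains to compare $q_1$ and $q_2$. The map $\Phi$ preserves the time orientation, so it intertwines the Green operators. Hence \eqref{eq_first} reads $G^+_{1,z}(\varphi_1-\varphi_2\circ\Phi)=0$ on $\cO$. By Theorem \ref{thm_ucp} and \eqref{eq_visible}, $\varphi_1=\varphi_2\circ\Phi$ on $M_1$. Therefore $u_1=u_2\circ\Phi$, and
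\begin{equation}\label{eq_q}
(q_1-q_2\circ\Phi)u_1^f=0,\qquad f\in C_0^\infty(\cO).
\end{equation}

Let $\psi\in C_0^\infty(M_1)$ be supported in the open set $\{q_1\ne q_2\circ\Phi\}$, which is disjoint from $\cO$. Let $w$ be the backward solution of $w=P_{1,-}^{-\alpha}(\psi-q_1w)$. By \eqref{eq_recip} and \eqref{eq_q},
\[
\langle w,f\rangle=\langle\psi,u_1^f\rangle=0,\qquad f\in C_0^\infty(\cO).
\]
So both $\varphi=\psi-q_1w$ and $P_{1,-}^{-\alpha}\varphi=w$ vanish on $\cO$. The time reversed Lemma \ref{lem_moment}, applied to the pair $(\varphi,0)$, gives $G^-_{1,z}\varphi=0$ on $\cO$ for all $z>0$. Then $\varphi=0$ by Theorem \ref{thm_ucp} and \eqref{eq_visible}. It follows that $w=0$, and hence $\psi=0$. We conclude that $q_1=q_2\circ\Phi$, which proves Theorem \ref{thm_main}.

\subsection{Proof of Corollary \ref{cor_main}}
Choose a closed ball $\mathcal B\supset K$, and $T$ with $\mathcal B\subset\{|t|<T\}$. Only (A2) has to be checked. The complement of $\mathcal B$ is connected, so $\p_t$ is future directed there. An inextendible timelike curve of $g_j$ stays outside $\mathcal B$ near both of its ends \cite[Lemma 14.13]{ON}. Thus $t\to\pm\infty$ at the future and past ends, respectively. The curve therefore meets $\{t=\pm T\}$, and it does so once, since $t$ increases at every crossing.

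So Theorem \ref{thm_main} applies. On the connected set $\R^{1+n}\setminus\mathcal B$, both $\Phi$ and the identity are local isometries from $g_1$ to $g_2$. They agree on a nonempty open subset, and hence on the whole set \cite[Proposition 3.62]{ON}.

\section{Proof of Theorem \ref{thm_ucp}}\label{sec_ucp}

On a globally hyperbolic manifold, $\tau$ is finite and continuous, and it satisfies the reverse triangle inequality. Causally related points are joined by a maximizing geodesic. A maximizing causal curve of positive length is, up to parametrization, an unbroken timelike geodesic. See \cite{BEE} and \cite[Chapter 14]{ON}.

The operator $Q=P-\p_y^2$ is, up to the potential, the wave operator of the globally hyperbolic metric $g+dy^2$ on $M\times\R$. Let $E^\pm$ be its Green operators. A causal curve in $M\times\R$ projects to a causal curve in $M$, whose length is at least the change of $y$. Hence, for $F\in\mathcal E'(M\times\R)$, every point $(x,y)\in\supp E^+F$ satisfies
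\begin{equation}\label{eq_speed}
x\in J^+(p),\quad |y-y'|\le\tau(p,x)\quad\text{for some }(p,y')\in\supp F.
\end{equation}
In particular, $E^+F$ has compact support in $y$, locally uniformly in $x$. Taking the Fourier transform in $y$ and using uniqueness of forward solutions, we get
\begin{equation}\label{eq_fourier}
\widehat{E^+F}(\cdot,m)=G^+_{m^2}\widehat F(\cdot,m),\qquad m\in\R.
\end{equation}

We use the following case of the unique continuation theorem for partially analytic coefficients, see \cite{Ta95}, \cite{RZ}, \cite{Ta99}, and case (H) in \cite[Section 1.2]{LL}. Let $Q$ be a second order operator in the variables $(x,y)$, with smooth coefficients independent of $y$ and real principal symbol $\mathfrak q$. Let $\phi$ be a smooth real function with $d\phi\ne0$ at a given point. Suppose that at this point the system
\begin{equation}\label{eq_pseudoconvex}
\mathfrak q(\zeta)=\{\mathfrak q,\phi\}(\zeta)=0,\qquad \zeta=(\xi,0)+i\lambda\,d\phi,
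\end{equation}
has no solution with $\xi$ real, $\lambda\ge0$, and $(\xi,\lambda)\ne0$. Then the level surface of $\phi$ is strongly pseudoconvex on the set where the frequency dual to $y$ vanishes. The theorem asserts that a smooth solution of $Qw=0$ that vanishes on one side of the surface near the point vanishes in a neighborhood of the point.

\begin{lem}\label{lem_local}
Let $\Psi$ be smooth and real near $x_1\in M$, with $-1<g(d\Psi,d\Psi)<0$ at $x_1$, and let $y_1=\Psi(x_1)$. Let $w=W*_y\chi$, where $W\in\mathcal D'(M\times\R)$ and $\chi\in C_0^\infty(\R)$. Assume that near $(x_1,y_1)$ we have $Qw=0$ and $\supp w\subset\{y\le\Psi(x)\}$. Then $w=0$ near $(x_1,y_1)$.
\end{lem}

\begin{proof}
The principal symbol of $Q$ is $g(\xi,\xi)+\eta^2$, where $\eta$ is dual to $y$. Because of the convolution, the wave front set of $w$ lies in $\{\eta=0\}$. A point of it over $(x_1,y_1)$ must therefore be of the form $(\xi,0)$ with $\xi$ null. The bicharacteristic through such a point is a null geodesic of $M$ at constant $y$. As $d\Psi$ is timelike, this curve is transversal to $\{y=\Psi(x)\}$, so it enters the region where $w=0$. By propagation of singularities, $w$ is smooth near $(x_1,y_1)$.

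Now put $\phi=y-\Psi(x)$ in \eqref{eq_pseudoconvex}. If $\lambda>0$, then
\[
\operatorname{Im}\{\mathfrak q,\phi\}(\zeta)=2\lambda\big(1+g(d\Psi,d\Psi)\big)\ne0.
\]
If $\lambda=0$, the system says that $g(\xi,\xi)=g(\xi,d\Psi)=0$. This forces $\xi=0$, again because $d\Psi$ is timelike. The theorem quoted above applies.
\end{proof}

We now prove Theorem \ref{thm_ucp}. Put $K=\supp u$ and $W=E^+(u\otimes\delta)$, and suppose that $(x_0,b)\notin\supp W$. By \eqref{eq_speed}, the set
\[
Z=\supp W\cap(J^-(x_0)\times\R)
\]
is compact, and on it $y\le\tau(K,x)\le b$.

We claim that there is $\delta\in(0,b)$ such that
\begin{equation}\label{eq_cone}
(x,y)\in Z,\quad \tau(x,x_0)=0\quad\Longrightarrow\quad y<b-\delta.
\end{equation}
By compactness it suffices to exclude $y=b$. In that case $x\ne x_0$, and a timelike geodesic of length $b$ runs from $K$ to $x$. Continue it by a causal curve from $x$ to $x_0$. The resulting curve has length at least $b=\tau(K,x_0)$, so it is maximizing, and hence timelike. This contradicts $\tau(x,x_0)=0$ and proves \eqref{eq_cone}.

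Let $W_\varepsilon=W*_y\chi_\varepsilon$, where $\chi_\varepsilon$ is a mollifier supported in $[-\varepsilon,\varepsilon]$. Then $QW_\varepsilon=0$ for $y>\varepsilon$. Define
\[
\vartheta(s)=\varepsilon+\tfrac12\Big(s-\delta+\sqrt{(s-\delta)^2+\varepsilon^2}\Big).
\]
This function satisfies
\[
0<\vartheta'<1,\qquad (s-\delta)_++\varepsilon<\vartheta(s)<(s-\delta)_++2\varepsilon.
\]
We shall show that
\begin{equation}\label{eq_max}
y\le\vartheta\big(b-\tau(x,x_0)\big)\quad\text{on }\ \supp W_\varepsilon\cap(J^-(x_0)\times\R).
\end{equation}

Suppose not. Then the difference of the two sides has a maximum $c>0$ on this compact set, attained at some $(x_1,y_1)$, and $y_1>\varepsilon$. If $\tau(x_1,x_0)=0$, then $y_1>\vartheta(b)>b-\delta+\varepsilon$, contrary to \eqref{eq_cone}. Hence $x_1\in I^-(x_0)$.

Take a maximizing geodesic from $x_1$ to $x_0$, and a point $x_2\ne x_1$ on it such that the segment from $x_1$ to $x_2$ lies in a convex normal neighborhood. For $x$ near $x_1$, let $\ell(x)$ be the length of the geodesic from $x$ to $x_2$ in that neighborhood. Then $\ell$ is smooth, $g(d\ell,d\ell)=-1$ by the Gauss lemma, and
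\[
\tau(x,x_0)\ge\ell(x)+\tau(x_2,x_0),
\]
with equality at $x_1$. Put
\[
\Psi(x)=c+\vartheta\big(b-\ell(x)-\tau(x_2,x_0)\big).
\]
As $\vartheta$ is increasing, $\supp W_\varepsilon\subset\{y\le\Psi(x)\}$ near $(x_1,y_1)$. Moreover, $\Psi(x_1)=y_1$ and $g(d\Psi,d\Psi)=-(\vartheta')^2\in(-1,0)$. Lemma \ref{lem_local} gives $(x_1,y_1)\notin\supp W_\varepsilon$. This contradiction proves \eqref{eq_max}.

Let $Y=\{x:\tau(x,x_0)>b-\delta\}$, an open subset of $I^-(x_0)$. By \eqref{eq_max}, $W_\varepsilon=0$ on $Y\times(2\varepsilon,\infty)$. Letting $\varepsilon\to0$ and using that $W$ is even in $y$, we see that over $Y$ the distribution $W$ is supported in $\{y=0\}$. Locally it is then a finite sum $\sum_{k\le l}a_k\otimes\delta^{(k)}$. The term of highest order in $QW$ is $-a_l\otimes\delta^{(l+2)}$, whereas $QW=u\otimes\delta$. So $a_l=0$, and by induction $W=0$ over $Y$. Hence $u=0$ on $Y$. But $Y$ contains the point of $K$ at which $\tau(\cdot,x_0)$ attains its maximum $b$. This contradiction proves the first assertion.

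For the second, \eqref{eq_fourier} shows that $W=0$ on $U\times\R$. Thus $\tau(K,x_0)=0$ for every $x_0\in U$, which means that $K\cap I^-(U)=\emptyset$.

\section{Proof of Theorem \ref{thm_res}}\label{sec_res}

\subsection{The final Cauchy data}
Let $\Delta_j$ be the Laplacian of the complete manifold $(N_j,h_{j,+})$, and let $L^2(N_j)$ refer to this metric. The functions
\begin{equation}\label{eq_cyclic}
(\zeta-\Delta_j)^{-1}\psi,\qquad \zeta>0,\quad\psi\in C_0^\infty(\omega),
\end{equation}
span a dense subspace of $L^2(N_j)$. Indeed, let $a$ be orthogonal to all of them. By uniqueness for the Stieltjes transform, the spectral measure of $\Delta_j$ associated with the pair $(a,\psi)$ vanishes for every $\psi$. The function $e^{-y\sqrt{-\Delta_j}}a$, which is harmonic on $N_j\times(0,\infty)$, therefore vanishes on $\omega\times(0,\infty)$. By elliptic unique continuation it vanishes identically, and so $a=0$.

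By \eqref{eq_res} and \eqref{eq_late}, the restrictions of the functions \eqref{eq_cyclic} to $\omega$ do not depend on $j$. By the resolvent identity, neither do their inner products. Hence there is a unitary map $\cU:L^2(N_1)\to L^2(N_2)$ with
\[
\cU(\zeta-\Delta_1)^{-1}\psi=(\zeta-\Delta_2)^{-1}\psi.
\]
It takes real functions to real functions, and the resolvent identity shows that it intertwines $\Delta_1$ and $\Delta_2$. By density, $(\cU a)|_\omega=a|_\omega$ for all $a\in L^2(N_1)$.

Let $S\subset\subset\cO$ be open and nonempty, and take $T$ so large that it serves for both manifolds and $\overline S\subset\{t<T\}$. Let $f\in C_0^\infty(S)$, $z>0$, and $u_j=G^+_{j,z}f$. We claim that
\begin{equation}\label{eq_final}
\cU u_1(t)=u_2(t),\qquad t\ge T.
\end{equation}
The difference of the two sides solves $(\p_t^2-\Delta_2+z)e=0$, with Cauchy data $a_0,a_1\in L^2(N_2)$ at $t=T$. By \eqref{eq_res} it vanishes on $[T,\infty)\times\omega$. Taking the Laplace transform, we get
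\[
(s^2+z-\Delta_2)^{-1}(sa_0+a_1)=0\quad\text{on }\omega,\qquad s>0.
\]
Since $z>0$, the left hand side is real analytic in $s\in\R$, so the identity holds for all real $s$. Its even and odd parts show that $(\zeta-\Delta_2)^{-1}a_k=0$ on $\omega$ for $k=0,1$ and $\zeta>z$. By analyticity this holds for all $\zeta>0$. The density of \eqref{eq_cyclic} gives $a_0=a_1=0$, which proves \eqref{eq_final}.

\subsection{Inner products of waves}
Let also $f'\in C_0^\infty(S)$, $z'>0$, and $u_j'=G^+_{j,z'}f'$. Green's formula on $\{t<T\}$ reads
\[
(z-z')\int_{t<T}u_ju_j'\,dV_{g_j}=\langle f,u_j'\rangle-\langle u_j,f'\rangle-\int_{N_j}(u_j'\p_tu_j-u_j\p_tu_j')\big|_{t=T}\,dV_{h_{j,+}}.
\]
By \eqref{eq_res} and \eqref{eq_final}, the right hand side is independent of $j$. So is the integral on the left, when $z\ne z'$.

For real $F\in C_0^\infty(S\times(0,\infty))$, define the real smooth function
\[
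v_j^F=(E_j^+F)|_{y=0}=\frac1{2\pi}\int_\R G^+_{j,m^2}\widehat F(\cdot,m)\,dm.
\]
The second equality is \eqref{eq_fourier}, and the integral converges in $\Ll$ by \eqref{eq_H1}. We call these functions \emph{states}. They satisfy $v_1^F=v_2^F$ on $\cO$. Since $F$ vanishes near $y=0$ and $E_j^+$ commutes with $\p_y$, we also have
\begin{equation}\label{eq_Pstate}
P_jv_j^F=v_j^{\p_y^2F}.
\end{equation}
By \eqref{eq_speed}, the states are supported in $I_j^+(S)$. Put
\[
D_j=I_j^+(S)\cap\{t<T\}.
\]
This is a relatively compact open set containing $S$. Integrating the equality of inner products over the two masses, we obtain
\begin{equation}\label{eq_gram}
\int_{D_1}v_1^Fv_1^{F'}\,dV_{g_1}=\int_{D_2}v_2^Fv_2^{F'}\,dV_{g_2}.
\end{equation}
In the rest of this section all function spaces are real.

\begin{lem}\label{lem_density}
Let $U\subset S$ be open and nonempty, let $a\ge0$, and put
\[
D_j(U,a)=\{x\in D_j:\tau_j(U,x)>a\}.
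\]
The restrictions to $D_j$ of the states $v_j^F$ with $F\in C_0^\infty(U\times(a,\infty))$ form a dense subspace of $L^2(D_j(U,a))$. Moreover, at any point of $D_j$, every $2$-jet is the $2$-jet of a state.
\end{lem}

\begin{proof}
We drop the index $j$. By \eqref{eq_speed}, these states are supported in the open set $\{\tau(U,\cdot)>a\}$. Suppose that $\mu\in\mathcal E'(M)$ annihilates all of them. Since
\[
\langle\mu,v^F\rangle=\langle E^-(\mu\otimes\delta),F\rangle,
\]
the distribution $E^-(\mu\otimes\delta)$ vanishes on $U\times(a,\infty)$. The time reversed Theorem \ref{thm_ucp} then shows that $\tau(p,\supp\mu)\le a$ for all $p\in U$. In other words, $\mu=0$ on $\{\tau(U,\cdot)>a\}$.

Taking $\mu\in L^2(D(U,a))$, extended by zero, gives the first statement. Taking $U=S$, $a=0$, and $\mu$ supported at one point of $D$ gives the second.
\end{proof}

Note that $D_j(S,0)=D_j$. By \eqref{eq_gram} and Lemma \ref{lem_density}, the rule $v_1^F\mapsto v_2^F$ extends to a unitary map
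\[
\cT:L^2(D_1)\to L^2(D_2).
\]
It takes $L^2(D_1(U,a))$ onto $L^2(D_2(U,a))$, so it intertwines the multiplications by the characteristic functions of these sets. Integrating over $a\ge0$, we see that $\cT$ intertwines the multiplications by $\tau_j(U,\cdot)$. Shrinking $U$ to a point and using the continuity of $\tau_j$, we get
\begin{equation}\label{eq_intertwine}
\cT\big(\tau_1(p,\cdot)v\big)=\tau_2(p,\cdot)\,\cT v,\qquad p\in S,\quad v\in L^2(D_1).
\end{equation}
Furthermore, $(\cT v)|_S=v|_S$ for all $v$, since this holds for states. Hence \eqref{eq_intertwine} implies that
\begin{equation}\label{eq_tauS}
\tau_1=\tau_2\quad\text{on }S\times S.
\end{equation}

\subsection{Construction of the isometry}
Define the continuous maps
\[
R_j:\overline{D_j}\to C(\overline S),\qquad R_j(x)=\tau_j(\cdot,x).
\]
We have $R_j(x)\ne0$ exactly when $x$ belongs to
\[
D_j^*=I_j^+(S)\cap\{t\le T\}.
\]
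This set is a manifold with boundary, whose interior is $D_j$.

The map $R_j$ is injective on $D_j^*$. To see this, let $R_j(x)=R_j(x')$, and choose $p\in S$ with $b=\tau_j(p,x)>0$. Let $\gamma$ be a maximizing unit speed geodesic from $p$ to $x$, and let $p'=\gamma(\varepsilon)\in S$ with $0<\varepsilon<b$. Then $\tau_j(p',x')=\tau_j(p',x)=b-\varepsilon$. The curve $\gamma|_{[0,\varepsilon]}$, followed by a maximizing geodesic from $p'$ to $x'$, has length $b=\tau_j(p,x')$. It is therefore an unbroken geodesic, and $x'=\gamma(b)=x$.

Evaluations at points of $S$ separate the points of the compact set $R_1(\overline{D_1})\cup R_2(\overline{D_2})$. By \eqref{eq_intertwine} and the Stone--Weierstrass theorem,
\begin{equation}\label{eq_algebra}
\cT\big((\beta\circ R_1)v\big)=(\beta\circ R_2)\,\cT v
\end{equation}
for every continuous function $\beta$ on that set. Thus $\beta$ vanishes on $R_1(\overline{D_1})$ if and only if it vanishes on $R_2(\overline{D_2})$, and the two ranges coincide. We obtain a bijection
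\[
\Phi=R_2^{-1}\circ R_1:D_1^*\to D_2^*.
\]
If $x_k\to x$ in $D_1^*$, then every limit point $x'$ of $\Phi(x_k)$ in the compact set $\overline{D_2}$ satisfies $R_2(x')=R_1(x)\ne0$, so $x'=\Phi(x)$. Hence $\Phi$ is continuous, and by symmetry it is a homeomorphism. By invariance of domain, $\Phi(D_1)=D_2$. By \eqref{eq_tauS}, $\Phi$ is the identity on $S$.

A continuous function with compact support in $D_2$ is constant on the fibers of $R_2$, so it has the form $\beta\circ R_2$ with $\beta$ continuous. It follows from \eqref{eq_algebra} that
\begin{equation}\label{eq_push}
\Phi_*\big(v_1^Fv_1^{F'}\,dV_{g_1}\big)=v_2^Fv_2^{F'}\,dV_{g_2}\quad\text{as measures on }D_2.
\end{equation}

Fix $x_0\in D_1$. By Lemma \ref{lem_density}, the linear functionals $F\mapsto v_1^F(x_0)$ and $F\mapsto v_2^F(\Phi(x_0))$ are nonzero. Choose $F_0$ on which neither vanishes. Comparing \eqref{eq_push} for the pairs $(F,F_0)$ and $(F_0,F_0)$, we find that
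\begin{equation}\label{eq_ratio}
\frac{v_1^F}{v_1^{F_0}}=\frac{v_2^F}{v_2^{F_0}}\circ\Phi
\end{equation}
for all $F$, in a fixed neighborhood of $x_0$. By Lemma \ref{lem_density}, we can choose $n+1$ of the ratios $v_2^F/v_2^{F_0}$ that form a coordinate system at $\Phi(x_0)$. So $\Phi$ is smooth near $x_0$. The same applies to $\Phi^{-1}$, and thus $\Phi:D_1\to D_2$ is a diffeomorphism.

Near $x_0$, \eqref{eq_ratio} says that $v_1^F=\kappa\,\Phi^*v_2^F$, where $\kappa$ is smooth, nonvanishing, and independent of $F$. Together with \eqref{eq_Pstate} this gives
\[
P_1(\kappa\,\Phi^*v)=\kappa\,\Phi^*(P_2v)
\]
for every state $v$ on $M_2$. States realize all $2$-jets at every point, so this is an identity of differential operators. Its principal part is $g_1=\Phi^*g_2$. Now \eqref{eq_push} shows that $\kappa^2=1$, so $\kappa$ is locally constant, and $V_1=V_2\circ\Phi$ follows.

Finally, we apply this construction to an increasing sequence of sets $S_k\subset\subset\cO$ with union $\cO$, and to an increasing sequence $T_k\to\infty$. We obtain isometries $\Phi_k:D_1^k\to D_2^k$ that preserve the potentials and fix $S_k$. Each point of $D_1^k$ is joined to $S_k$ by a timelike curve in $D_1^k$, so every component of $D_1^k$ meets $S_k$. Therefore $\Phi_{k+1}=\Phi_k$ on $D_1^k$. By \eqref{eq_visible}, the sets $D_j^k$ exhaust $M_j$, and the maps $\Phi_k$ combine to the required diffeomorphism. Theorem \ref{thm_res} is proved.

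\section{Proof of Proposition \ref{prop_direct}}\label{sec_direct}

The energy estimate bounds $G_z^+$ on $L^2$ by $Cz^{-1/2}$, which suffices in \eqref{eq_def} only for $\alpha>1/2$. To reach all $\alpha$ we use cancellation between different masses, in the manner of Kato's smoothing estimates \cite{Ka}.

By \cite{BS} we may write $M=\R\times\Sigma$ and $g=-\beta^2d\theta^2+g_\theta$, where $\beta>0$, the level sets of $\theta$ are Cauchy hypersurfaces, and $\theta$ increases to the future. Fix a compact set $\cK\subset\{a<\theta<b\}$. For $\varphi$ supported in $\cK$, the restriction of $G_z^+\varphi$ to $\{\theta\le b\}$ is supported in the compact set $J^+(\cK)\cap\{\theta\le b\}$. Embed a neighborhood of the projection of this set to $\Sigma$ in a closed Riemannian manifold $X$, and extend $\beta$, $g_\theta$, and $V$ smoothly to $\Omega=[a,b]\times X$. This does not change the solutions in question. We may thus work on $\Omega$, where $G_z\varphi$ denotes the solution with zero Cauchy data at $\theta=a$. It suffices to consider real functions.

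Write $dV_{g_\theta}=\mu\,dV_X$. Let $\gamma_\theta u=(u,\mu\beta^{-1}\p_\theta u)$ be the Cauchy data of $u$ at time $\theta$, and put
\[
\sigma\big((u,\pi),(u',\pi')\big)=\int_X(\pi u'-u\pi')\,dV_X.
\]
With pairings taken over $\Omega$, Green's formula is
\begin{equation}\label{eq_green}
\langle Pu,u'\rangle-\langle u,Pu'\rangle=\sigma(\gamma_bu,\gamma_bu')-\sigma(\gamma_au,\gamma_au').
\end{equation}
For a solution of $(P+z)u=\varphi$, the energy
\[
\mathcal E(\theta)=\int_X\big(\beta^{-1}|\p_\theta u|^2+\beta|\nabla u|_{g_\theta}^2+\beta(1+z)|u|^2\big)\mu\,dV_X
\]
satisfies $|\mathcal E'|\le C\mathcal E+C\|\varphi(\theta)\|_{L^2}\mathcal E^{1/2}$, uniformly in $z\ge0$. Hence
\begin{equation}\label{eq_energy}
\mathcal E(\theta)^{1/2}\le C\mathcal E(\theta')^{1/2}+C\Big|\int_{\theta'}^\theta\|\varphi(s)\|_{L^2}\,ds\Big|.
\end{equation}

Let $\lambda\ge1$, $I=[\lambda^2/2,2\lambda^2]$, and $\Lambda=(\lambda^2-\Delta_X)^{1/2}$. The constants below do not depend on $\lambda$. Let $\cH_s$ be the space of Cauchy data with the norm
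\[
\big(\|\Lambda^su\|_{L^2}^2+\|\Lambda^{s-1}\pi\|_{L^2}^2\big)^{1/2}.
\]
The form $\sigma$ identifies the dual of $\cH_s$ isometrically with $\cH_{1-s}$. By \eqref{eq_energy}, the propagator of $P+z$ is bounded on $\cH_1$ in both time directions, uniformly for $z\in I$. It preserves $\sigma$, so it is uniformly bounded on $\cH_0$ as well. By interpolation it is uniformly bounded on $\cH=\cH_{1/2}$. The truncated Hilbert transforms are uniformly bounded on $L^2(\R;\cH)$, and therefore
\begin{equation}\label{eq_hilbert}
\Big|\iint_{|z-z'|>\varepsilon}\frac{\sigma(\Gamma(z),\Gamma(z'))}{z-z'}\,dz\,dz'\Big|\le C\|\Gamma\|^2_{L^2(I;\cH)},\qquad \Gamma\in L^2(I;\cH).
\end{equation}

Let $\Gamma(z)$, $z\in I$, be a continuous family of smooth Cauchy data. Let $u_z$ solve $(P+z)u_z=0$ with $\gamma_bu_z=\Gamma(z)$. By \eqref{eq_green},
\[
(z'-z)\langle u_z,u_{z'}\rangle=\sigma(\gamma_bu_z,\gamma_bu_{z'})-\sigma(\gamma_au_z,\gamma_au_{z'}).
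\]
Thus \eqref{eq_hilbert} gives $\|\int_Iu_z\,dz\|_{L^2(\Omega)}\le C\|\Gamma\|_{L^2(I;\cH)}$. For smooth $\varphi$, \eqref{eq_green} also gives $\langle\varphi,u_z\rangle=\sigma(\gamma_bG_z\varphi,\Gamma(z))$. By duality,
\begin{equation}\label{eq_kato}
\int_I\|\gamma_bG_z\varphi\|_{\cH}^2\,dz\le C\|\varphi\|^2_{L^2(\Omega)}.
\end{equation}

For real $\rho\in C_0^\infty((1/2,2))$, put
\[
B_\rho=\int\rho(z/\lambda^2)G_z\,dz,\qquad \rho^\sharp(s)=\rho(s)\,\mathrm{p.v.}\!\int\frac{\rho(s')}{s-s'}\,ds'.
\]
Then $\rho^\sharp\in C_0^\infty((1/2,2))$. Once more by \eqref{eq_green},
\[
(z-z')\langle G_z\varphi,G_{z'}\varphi\rangle=\langle G_{z'}\varphi,\varphi\rangle-\langle G_z\varphi,\varphi\rangle-\sigma(\gamma_bG_z\varphi,\gamma_bG_{z'}\varphi).
\]
Multiply by $\rho(z/\lambda^2)\rho(z'/\lambda^2)/(z-z')$, integrate over $|z-z'|>\varepsilon$, and let $\varepsilon\to0$. The first two terms on the right contribute $-2\langle B_{\rho^\sharp}\varphi,\varphi\rangle$. The last one is bounded by \eqref{eq_hilbert} and \eqref{eq_kato}. With operator norms on $L^2(\Omega)$, we get
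\[
\|B_\rho\|^2\le2\|B_{\rho^\sharp}\|+C_\rho.
\]
By \eqref{eq_energy}, $\|B_\rho\|\le C_\rho\lambda$ for every $\rho$. Each application of the last inequality halves the exponent of $\lambda$. Hence
\begin{equation}\label{eq_dyadic}
\|B_\rho\|\le C_{\rho,\epsilon}\lambda^\epsilon\quad\text{for every }\epsilon>0.
\end{equation}

Now insert a smooth dyadic partition of unity in \eqref{eq_def}. Apart from one term with bounded $z$, the terms have the form $\lambda^{-2\alpha}B_\rho$, with $\lambda^2=2^l$, $l\ge0$, and a fixed $\rho$. By \eqref{eq_dyadic} the series converges in operator norm. As $\cK$, $a$, and $b$ are arbitrary, $P_+^{-\alpha}:\Lc(M)\to\Ll(M)$ is continuous.

Let $1_J$ be the characteristic function of $\{\theta\in J\}$, where $J\subset[a,b]$ is an interval. By \eqref{eq_energy}, each partial sum $A'$ of the series satisfies $\|1_JA'1_J\|\le C_{A'}|J|$. It follows that
\begin{equation}\label{eq_short}
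\sup_{|J|\le\delta}\|1_JP_+^{-\alpha}1_J\|\to0\quad\text{as }\delta\to0.
\end{equation}

To solve \eqref{eq_volterra}, take $T$ with $K\subset\{t<T\}$. Let $\cK=J^+(K)\cap\{t\le T\}$, and let $A=1_{\cK}P_+^{-\alpha}1_{\cK}$, acting on $L^2(\cK)$. Divide $[a,b]$ into finitely many short intervals. By causality, $Aq$ is block triangular with respect to this division, and by \eqref{eq_short} its diagonal blocks have norm less than one. So $1+Aq$ is invertible. Put
\[
u_0=(1+Aq)^{-1}(v|_{\cK}),\qquad u=v-P_+^{-\alpha}(qu_0).
\]
Then $u$ is supported in $J^+(K)$ and equals $u_0$ on $\cK$. Since $q=0$ for $t\ge T$, we have $qu=qu_0$, and $u$ solves \eqref{eq_volterra}. Conversely, any solution supported in $J^+(K)$ must equal $u_0$ on $\cK$, and is therefore this one. The statements for $P_-^{-\alpha}$ follow by reversing time. This proves Proposition \ref{prop_direct}.

\begin{thebibliography}{99}

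\bibitem{AFO} S. Alexakis, A. Feizmohammadi, L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. \textbf{229} (2022), 87--138.

\bibitem{Al} S. Alinhac, \emph{Non-unicit\'e du probl\`eme de Cauchy}, Ann. of Math. \textbf{117} (1983), 77--108.

\bibitem{Ba} A. V. Balakrishnan, \emph{Fractional powers of closed operators and the semigroups generated by them}, Pacific J. Math. \textbf{10} (1960), 419--437.

\bibitem{Bar} C. B\"ar, \emph{Green-hyperbolic operators on globally hyperbolic spacetimes}, Comm. Math. Phys. \textbf{333} (2015), 1585--1615.

\bibitem{BGP} C. B\"ar, N. Ginoux, F. Pf\"affle, \emph{Wave equations on Lorentzian manifolds and quantization}, EMS, 2007.

\bibitem{BEE} J. Beem, P. Ehrlich, K. Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem{Be} M. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

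\bibitem{BD} M. Belishev, M. Demchenko, \emph{Elements of noncommutative geometry in inverse problems on manifolds}, J. Geom. Phys. \textbf{78} (2014), 29--47.

\bibitem{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations \textbf{17} (1992), 767--804.

\bibitem{BS} A. Bernal, M. S\'anchez, \emph{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. \textbf{257} (2005), 43--50.

\bibitem{Ca} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. \textbf{25} (1958), 45--56.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu, L. Tao, \emph{Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map}, arXiv:2608.29332.

\bibitem{CO} M. Choulli, E. M. Ouhabaz, \emph{Fractional anisotropic Calder\'on problem on complete Riemannian manifolds}, Commun. Contemp. Math. \textbf{26} (2024).

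\bibitem{DW} N. V. Dang, M. Wrochna, \emph{Complex powers of the wave operator and the spectral action on Lorentzian scattering spaces}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{EGV} A. Enciso, M. Gonz\'alez, B. Vergara, \emph{Fractional powers of the wave operator via Dirichlet-to-Neumann maps in anti-de Sitter spaces}, J. Funct. Anal. \textbf{273} (2017), 2144--2166.

\bibitem{Es} G. Eskin, \emph{Inverse problems for general second order hyperbolic equations with time-dependent coefficients}, Bull. Math. Sci. \textbf{7} (2017), 247--307.

\bibitem{FGKRSU} A. Feizmohammadi, T. Ghosh, K. Krupchyk, A. R\"uland, J. Sj\"ostrand, G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem with external data}, arXiv:2502.00710.

\bibitem{FGKU} A. Feizmohammadi, T. Ghosh, K. Krupchyk, G. Uhlmann, \emph{Fractional anisotropic Calder\'on problem on closed Riemannian manifolds}, J. Differential Geom. (2025); arXiv:2112.03480.

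\bibitem{FKU24} A. Feizmohammadi, K. Krupchyk, G. Uhlmann, \emph{Calder\'on problem for fractional Schr\"odinger operators on closed Riemannian manifolds}, arXiv:2407.16866.

\bibitem{FKU26} A. Feizmohammadi, K. Krupchyk, G. Uhlmann, \emph{Fractional Calder\'on problem with a potential}, arXiv:2610.06766.

\bibitem{FR} F. Finster, M. Reintjes, \emph{A non-perturbative construction of the fermionic projector on globally hyperbolic manifolds II}, Adv. Theor. Math. Phys. \textbf{20} (2016), 1007--1048.

\bibitem{GSU} T. Ghosh, M. Salo, G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE \textbf{13} (2020), 455--475.

\bibitem{GU} T. Ghosh, G. Uhlmann, \emph{The Calder\'on problem for nonlocal operators}, arXiv:2110.09265.

\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.

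\bibitem{KLW} P.-Z. Kow, Y.-H. Lin, J.-N. Wang, \emph{The Calder\'on problem for the fractional wave equation: uniqueness and optimal stability}, SIAM J. Math. Anal. \textbf{54} (2022), 3379--3419.

\bibitem{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. \textbf{212} (2018), 781--857.

\bibitem{LLR} R.-Y. Lai, Y.-H. Lin, A. R\"uland, \emph{The Calder\'on problem for a space-time fractional parabolic equation}, SIAM J. Math. Anal. \textbf{52} (2020), 2655--2688.

\bibitem{LLS} M. Lassas, T. Liimatainen, M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. \textbf{377} (2020), 19--67.

\bibitem{LOY} M. Lassas, L. Oksanen, Y. Yang, \emph{Determination of the spacetime from local time measurements}, Math. Ann. \textbf{365} (2016), 271--307.

\bibitem{LL} C. Laurent, M. L\'eautaud, \emph{Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves}, J. Eur. Math. Soc. \textbf{21} (2019), 957--1069.

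\bibitem{ORS1} L. Oksanen, Rakesh, M. Salo, \emph{Rigidity in the Lorentzian Calder\'on problem with formally determined data}, arXiv:2409.18604.

\bibitem{ORS2} L. Oksanen, Rakesh, M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem{OS} L. Oksanen, M. Sarkkinen, \emph{Counterexamples to the Lorentzian Calder\'on problem}, arXiv:2604.20320.

\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian geometry}, Academic Press, 1983.

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Ri} M. Riesz, \emph{L'int\'egrale de Riemann--Liouville et le probl\`eme de Cauchy}, Acta Math. \textbf{81} (1949), 1--223.

\bibitem{RZ} L. Robbiano, C. Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998), 493--539.

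\bibitem{St} R. Strichartz, \emph{Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. \textbf{52} (1983), 48--79.

\bibitem{Ta95} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem{Ta99} D. Tataru, \emph{Unique continuation for operators with partially analytic coefficients}, J. Math. Pures Appl. \textbf{78} (1999), 505--521.

\end{thebibliography}

\end{document}
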